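\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde O}

\title{Packing Forests in Almost-Quadratic Time\\
via Residual Graph Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to find $k$ edge-disjoint forests of maximum total size in a simple
$n$-vertex graph in $n^{2+o(1)}$ expected time, for every $k$. The same time
suffices to construct a maximum packing of edge-disjoint spanning trees, and a
partition of the edges into the fewest possible forests. On dense graphs this is
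optimal up to the $n^{o(1)}$ factor, and the earlier exact algorithms known to us
take cubic time. For $m$ edges our bound is
$O(m)+\min\{n^2,k^2n,m^{4/3}\}\cdot n^{o(1)}$.

The algorithm resembles the residual graph sparsification used for maximum flow by
Karger and Levine [SICOMP '15] and by Goranci, Henzinger, R\"acke and Sricharan
[2025], but works with exchanges between forests. One augmentation can reverse a large
part of the residual graph of a forest packing. Our main tool is a balanced
subgraph of this graph whose representation is unaffected by such reversals, and
which yields each augmenting path in $\tO(n)$ amortized time.
\end{abstract}

\section{Introduction}

In the \emph{$k$-forest problem} we are given an undirected graph and must find
$k$ edge-disjoint forests that together contain as many edges as possible. It
includes two basic problems of combinatorial optimization: packing edge-disjoint
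spanning trees, and covering the edges by forests. Tutte and Nash-Williams
characterized their optima~\cite{Tut61,NW61,NW64}, and Edmonds' matroid
partitioning algorithm solves them in polynomial time~\cite{Edm65}.

Work on faster algorithms has taken three directions. The first speeds up
matroid augmenting paths. It runs from Roskind and Tarjan~\cite{RT85} and Gabow
and Westermann~\cite{GW92} to the $\tO(m+(kn)^{3/2})$ bound of Blikstad,
Mukhopadhyay, Nanongkai and Tu~\cite{BMNT23} and of
Quanrud~\cite{Qua24}.\footnote{The notation $\tO(\cdot)$ hides factors
polylogarithmic in $n$.} The second asks for less, either an approximate
solution~\cite{Kar98,Qua24} or only the number of forests needed for a
cover~\cite{CFLLP25}. The third uses almost-linear time maximum
flow~\cite{CKL22}: Arkhipov and Kolmogorov~\cite{AK24} obtained an exact algorithm
that is almost linear for subpolynomial $k$, with a factor of $k^3$ in general.
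Table~\ref{tab} lists the exact bounds.

A dense graph can contain $\Theta(n)$ disjoint spanning trees, and for
$k=\Theta(n)$ all the earlier bounds in the table are at least cubic. This
contrasts with flows and matchings, where sparsifying the residual graph has led
to augmenting-path algorithms with almost-quadratic running
time~\cite{KL15,GHRS25,Li26,LLZ26}. We therefore ask:

\begin{tcolorbox}
\centering
Can an optimal packing of forests in a dense graph be constructed in
almost-linear time?
\end{tcolorbox}

For simple graphs it can.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that solves the $k$-forest problem on a simple
graph with $n$ vertices and $m$ edges in expected time
\[
O(m)+\min\{n^2,\;k^2n,\;m^{4/3}\}\cdot n^{o(1)}.
\]
On multigraphs with $m=n^{O(1)}$ its expected time is $O(m)+k^2n^{1+o(1)}$.
\end{theorem}

A graph has $k$ disjoint spanning trees exactly when the optimum is $k(n-1)$, and
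it is covered by $k$ forests exactly when the optimum is $m$. Binary search on
$k$ gives the following.

\begin{corollary}
In a simple graph, a maximum collection of edge-disjoint spanning trees and a
partition of the edges into a minimum number of forests can both be constructed
in expected time $\min\{n^2,m^{4/3}\}\cdot n^{o(1)}$.
\end{corollary}

Since $\min\{n^2,k^2n\}\le kn^{3/2}$, Theorem~\ref{thm:main} improves the term
$(kn)^{3/2}$ by a factor of at least $\sqrt k/n^{o(1)}$ for every $k$. We do not
obtain almost-linear time at intermediate densities, or for multigraphs with
large $k$, and we do not treat edge weights.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Graphs} & \textbf{Running time} & \textbf{Dense case} & \textbf{Reference}\\
\midrule
Multigraphs & $\tO(m+k^2n^2)$ & $n^4$ & \cite{RT85}\\
Multigraphs & $\tO(m+kn^2)$, among other bounds & $n^3$ & \cite{GW92}\\
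Multigraphs & $\tO(m+(kn)^{3/2})$ & $n^3$ & \cite{BMNT23,Qua24}\\
Multigraphs & $\tO(k^3\min\{kn,m\})+km^{1+o(1)}$ & $n^5$ & \cite{AK24}\\
\midrule
Multigraphs & $O(m)+k^2n^{1+o(1)}$ & $n^3$ & Theorem~\ref{thm:main}\\
Simple & $O(m)+\min\{n^2,k^2n,m^{4/3}\}\,n^{o(1)}$ & $n^2$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Exact algorithms for the $k$-forest problem. The dense case is
$m=\Theta(n^2)$ and $k=\Theta(n)$, with $n^{o(1)}$ factors omitted.}
\label{tab}
\end{table}

\subsection{Technical Overview}

Karger and Levine~\cite{KL15} avoid reading the whole residual graph for every
augmentation. While an undirected flow is far from maximum, its residual graph is
\emph{balanced}, meaning that each cut has comparable capacity in its two
directions. A sample of $\tO(n)$ arcs then contains an augmenting path. Goranci,
Henzinger, R\"acke and Sricharan~\cite{GHRS25} showed that this remains useful in
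a changing graph if the sparsifier rests on data that updates leave untouched. In
their case the data are Nagamochi--Ibaraki indices. Our setting differs from theirs in
two ways.

To insert an edge at a vertex $v$ into $k$ forests, direct every forest toward
$v$ and look for a directed path from the new edge to a vertex that some forest
does not connect to $v$. This residual graph has about $kn$ arcs. It is not
balanced, since a set can be entered by far more arcs than leave it, so the
sampling theorems of~\cite{KL15,GHRS25} do not apply. Moreover, each exchange
reverses a tree path, so one augmentation may reverse far more than $n$ arcs. We
therefore use two other sparse stand-ins for the residual
graph.

Suppose first that every edge is owned by one of its ends, and that no vertex owns
more than $k$ edges. We insert the edges owner by owner in random order, keeping
the waiting vertices in distinct components of every forest. Each search is then
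confined to a component $X$, and the sizes of these components add up to
$\tO(kn)$ in expectation. A full search reads $k|X|$ arcs, which already gives
$\tO(k^2n)$ time.

In a simple graph we hold back a dominating set of $\tO(n/k)$ \emph{pivots}. For
every other vertex, a counting argument identifies $O(|X|)$ residual arcs that
contain an augmenting path. Using a dominating or sampled set to save flow
computations goes back to connectivity algorithms for simple
graphs~\cite{Mat87,CQ21}.

For each pivot we compute one maximum flow in the residual graph. Its support is
a balanced subgraph, and we keep a balanced subgraph through all of the pivot's
augmentations. We cannot afford to list its arcs. Instead we attach every edge to
one end, its \emph{anchor}, and call an arc \emph{live} when it points to its
anchor. Reversing a tree path changes which arcs are live, but it changes no
anchor. The anchor counts suffice to follow live arcs a whole tree path at a time.
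A pivot thus costs $(kn)^{1+o(1)}$, and all pivots together cost $n^{2+o(1)}$.

Finally, we remove the assumption on owners. Nagamochi--Ibaraki indices reduce the
graph to $\tO(kn)$ edges. As in~\cite{AK24}, we alternate between choosing an
orientable subgraph by maximum flow and packing forests in it. That paper uses
$\tO(k)$ such rounds. By adding the sampling lemma of Karger, Klein and
Tarjan~\cite{KKT95}, we need only $n^{o(1)}$.

\section{Preliminaries}

\subsection{Graphs and forests}

The input graph is undirected, has no loops or isolated vertices, and satisfies
$k\le m=n^{O(1)}$. We write $e_I(S)$ for the number of edges of $I$ with both ends
in $S$.

\paragraph{Independence}
An edge set is \emph{independent} if it can be partitioned into $k$ forests
$F_1,\dots,F_k$. We always store such a partition with it.

\begin{fact}[\cite{NW64,Edm65}]\label{fact:nw}
The independent sets form a matroid. A set $I$ is independent if and only if
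$e_I(S)\le k(|S|-1)$ for every nonempty vertex set $S$.
\end{fact}

The $k$-forest problem asks for a base of this matroid. A nonempty set $S$ is
\emph{tight} for an independent set $I$ if $e_I(S)=k(|S|-1)$, or equivalently if
every $F_c[S]$ is connected. The union of two intersecting tight sets is tight, so
the maximal tight sets partition the vertices. By Fact~\ref{fact:nw}, an edge
outside $I$ is spanned by $I$ exactly when its ends lie in a common tight set.

\paragraph{Orientations}
A \emph{$k$-orientation} assigns each edge to one of its ends, its \emph{owner},
so that each vertex owns at most $k$ edges. Every independent set has one,
obtained by rooting its forests.

\begin{definition}[NI index~\cite{NI92}]
Partition the edges into $N_1,N_2,\dots$, where $N_i$ is a maximal forest among the
edges outside $N_1\cup\dots\cup N_{i-1}$. The edges of $N_i$ have NI index $i$.
\end{definition}

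Such a partition can be computed in $O(m)$ time~\cite{NI92}.

\subsection{Residual graphs}

Add a vertex $\rho$ to the vertex set $V$. Extend each $F_c$ to a spanning tree
$T_c$ of $V\cup\{\rho\}$ by joining one vertex of each component, its \emph{root},
to $\rho$ with a \emph{virtual} edge. All other edges are \emph{real}. A real edge
is \emph{covered} if it belongs to some tree.

\begin{definition}[Residual graph]
For $v\in V$, the digraph $D_v$ consists of the edges of every $T_c$, directed
toward $v$, and the uncovered edges owned by $v$, directed away from $v$. For
$g\in T_c$, let $S(g)$ be the vertex set of the component of $T_c-g$ that does not
contain $v$.
\end{definition}

Every vertex other than $v$ has exactly one outgoing arc in each tree. If $v$ is a
root of $F_c$, we call $c$ \emph{open} and write $X_c$ for the component of $v$ in
$F_c$. For the edge $v\rho\in T_c$, the set $S(v\rho)$ is the complement of $X_c$.

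\begin{definition}[Augmenting trail]
An augmenting trail is a pair $(W,z)$. Here $z$ is a virtual edge, and $W$ is a
directed walk in $D_v$ on distinct real edges that starts at $v$, never returns to
$v$, and ends in $S(z)$. It has \emph{$\ell$ pieces} if, after its first edge, it
is the concatenation of $\ell$ directed paths, each inside one tree. A piece is
specified by its tree and its two ends.
\end{definition}

The first edge of $W$ is necessarily uncovered.

\subsection{Data Structures}

We use the following two tools as black boxes.

\begin{fact}[Dynamic trees~\cite{ST83,AHLT05}]\label{fact:trees}
Rooted trees on $O(n)$ vertices can be maintained under links, cuts, changes of
root, and changes of edge labels and vertex marks, in $O(\log n)$ amortized time
per operation. In the same time one can obtain a depth, a subtree size, the
ancestor at a given depth, the nearest marked proper ancestor, or the edge of
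largest label on a path.
\end{fact}

While working on $D_v$ we root these structures at $v$. Finding the outgoing arc
of a vertex in a given tree, or testing membership in $S(g)$, then takes
$O(\log n)$ amortized time.

\begin{fact}[Maximum flow~\cite{CKL22,vdB23}]\label{fact:flow}
An integral maximum flow in a digraph with $M$ arcs and polynomially bounded
integer capacities can be computed deterministically in $M^{1+o(1)}$ time.
\end{fact}

\section{Packing Forests in Oriented Graphs}\label{sec:oriented}

This section proves the following special case. Section~\ref{sec:reduction}
reduces the general problem to it.

\begin{theorem}\label{thm:oriented}
Given an $n$-vertex multigraph $H$ with a $k$-orientation, a base of $H$ can be
computed in $O(k^2n\log^3n)$ expected time. If $H$ is simple and $k\le n$, it can
also be computed in $n^{2+o(1)}$ expected time.
\end{theorem}

We rely on three lemmas, proved in Sections~\ref{sec:exchange}
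and~\ref{sec:sparse}. The first carries out an augmentation. Its cost depends on
the number of pieces and not on the length of the trail.

\begin{lemma}[Exchange]\label{lem:exchange}
Given an augmenting trail $(W,z)$ with $\ell$ pieces, the trees can be modified in
$O((\ell+1)\log^2n)$ amortized time so that the first edge of $W$ becomes covered,
all covered edges stay covered, and exactly one virtual edge is deleted. At most
$\ell+1$ edges enter a new tree, and all of them lie on $W$. There are two modes.
\begin{itemize}
\item In \emph{plain} mode, the deleted edge is $z$.
\item In \emph{cautious} mode, the deleted edge is $z$ or a virtual edge at $v$,
and $X_c$ is unchanged for every $c$ that remains open.
\end{itemize}
\end{lemma}

The other two avoid reading the whole residual graph for each augmentation.

\begin{lemma}[Sparse search]\label{lem:sparse}
Suppose that the real edges form a simple graph, that $v$ owns an uncovered edge,
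and that $c$ is open. Suppose also that every $y\in X_c\setminus\{v\}$ is a root of
no forest, and is joined by a known covered edge to a vertex $\mu(y)\ne v$ that is
a root of every forest. Then an augmenting trail with at most three edges and with
$z=v\rho\in T_c$ can be found by inspecting $O(|X_c|)$ arcs of $D_v$.
\end{lemma}

\begin{lemma}[Star insertion]\label{lem:star}
Let $I$ be independent, and let $A$ be a set of at most $k$ further edges, all
owned by one vertex $v$. Then $I$ can be extended to a base of $I\cup A$ in
$(kn)^{1+o(1)}$ time.
\end{lemma}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Inserting the edges owned by a vertex set $V_0$}\label{alg:insert}
let every $T_c$ be the star of virtual edges centered at $\rho$\;
\For{$v\in V_0$ in uniformly random order}{
  \While{$v$ owns an uncovered edge}{
    choose an open $c$ with $|X_c|$ minimum\;
    \eIf{\textsc{Search}$(v,c)$ returns an augmenting trail}{
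      apply Lemma~\ref{lem:exchange} to it in cautious mode\;
    }{
      discard the uncovered edges owned by $v$\;
    }
  }
}
\end{algorithm}

Both parts of Theorem~\ref{thm:oriented} use Algorithm~\ref{alg:insert}. A vertex
is \emph{finished} once its turn in the outer loop has ended. It is \emph{waiting}
if its turn has not begun or if it lies outside $V_0$.

\paragraph{The general algorithm}
Take $V_0=V$. The procedure \textsc{Search} runs breadth-first search from $v$ in
$D_v$. If it follows a real arc out of $X_c$, it returns the search path with
$z=v\rho\in T_c$. If it first meets a virtual arc $x\to\rho$, it returns the path
to $x$ with that arc as $z$. If neither happens, it fails.

\paragraph{The algorithm for simple graphs}
\begin{enumerate}
\item Add $k$ dummy vertices that own no edges. Give each original vertex new
edges to distinct dummies until it owns exactly $k$ edges. The graph stays simple.
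\item Sample each original vertex independently with probability $(\ln k)/k$. An
original vertex is a \emph{pivot} if it is sampled, or if it owns no edge to a
sampled vertex or a dummy. Let $V_0$ be the set of the other original vertices.
For each $y\in V_0$, record an owned edge from $y$ to a pivot or dummy $\mu(y)$.
\item Run Algorithm~\ref{alg:insert}, using Lemma~\ref{lem:sparse} as
\textsc{Search}. Then delete the dummies and their edges.
\item For each pivot in turn, apply Lemma~\ref{lem:star} to the covered edges and
the edges owned by that pivot.
\end{enumerate}

We first check that both algorithms are well defined.

\begin{lemma}\label{lem:invariants}
In both uses of Algorithm~\ref{alg:insert}, the following hold.
\begin{enumerate}
\item[(a)] Every waiting vertex is a root of every forest.
\item[(b)] A turn has at most $k$ searches. At the $j$-th search at least $k-j+1$
indices are open, and their sets $X_c$ are as they were when the turn began.
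\end{enumerate}
In the algorithm for simple graphs, Lemma~\ref{lem:sparse} applies to every
search.
\end{lemma}
\begin{proof}
We use induction over the searches. The only root of $F_c$ in $X_c$ is $v$, so by
(a) all vertices of $X_c\setminus\{v\}$ are finished. Each augmentation deletes one
virtual edge, at $v$ or at such a vertex. This preserves (a).

All indices are open when a turn begins. Each search either covers one of the at
most $k$ edges owned by $v$ or ends the turn. Thus (b) follows from the guarantee
of cautious mode.

In the algorithm for simple graphs, all earlier searches succeeded and deleted a
virtual edge at the vertex then being processed. A finished vertex $y$ has
therefore lost all $k$ of its virtual edges, and all edges it owns are covered.
The vertex $\mu(y)$ is waiting. These are the hypotheses of
Lemma~\ref{lem:sparse}.
\end{proof}

\subsection{Running time}

\begin{lemma}\label{lem:sizes}
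The sum of $|X_c|$ over all calls \textsc{Search}$(v,c)$ has expectation
$O(kn\log n)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:invariants}(b), the set used in the $j$-th search of a turn is no
larger than the $j$-th smallest of $X_1,\dots,X_k$ at the start of that turn. So the
turn contributes at most $\sum_c|X_c|$.

Condition on the history up to a moment between turns at which $q$ vertices of
$V_0$ are waiting. They lie in distinct components of each forest, and there are at
most $2n$ vertices, including dummies. The next vertex is uniform among the $q$, so
its expected contribution is at most $2kn/q$. Summing over $q$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:time}
The two algorithms meet the time bounds of Theorem~\ref{thm:oriented}.
\end{lemma}
\begin{proof}
Rooting the data structures at $v$ and sorting the sets $X_c$ by size takes
$O(k\log n)$ amortized time per turn. A breadth-first search inspects $O(k|X_c|)$
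arcs and returns a path with at most $|X_c|$ edges. We treat each edge after the
first as one piece. By Lemmas~\ref{lem:exchange} and~\ref{lem:sizes}, the general
algorithm takes $O(k^2n\log^3n)$ expected time.

For simple graphs a search inspects only $O(|X_c|)$ arcs, so Steps 1--3 take
$\tO(kn)$ expected time. A vertex that owns no edge to a dummy owns edges to $k$
distinct original vertices. None of them is sampled with probability
$(1-(\ln k)/k)^k\le1/k$. The expected number of pivots is therefore at most
$n(1+\ln k)/k$. Each costs $(kn)^{1+o(1)}$, for a total of $n^{2+o(1)}$.
\end{proof}

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
Both algorithms return a base of $H$.
\end{lemma}
\begin{proof}
The covered edges of $H$ form an independent set that only grows. It suffices to
show that every edge left out is spanned by this set at some time.

Suppose that a breadth-first search fails, and let $C$ be the set it reached. In
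every tree, the outgoing arc of each $x\in C\setminus\{v\}$ is real and stays in
$C$. Hence $C$ contains $k(|C|-1)$ covered edges and is tight. It also contains
both ends of every edge that is then discarded, so those edges are spanned.

In the algorithm for simple graphs, Step 3 covers all edges owned by $V_0$. The
edges left out in Step 4 are spanned by Lemma~\ref{lem:star}.
\end{proof}

Lemmas~\ref{lem:time} and~\ref{lem:correct} prove Theorem~\ref{thm:oriented}.

\section{Augmenting Along Implicit Trails}\label{sec:exchange}

An augmenting trail need not itself be a valid sequence of exchanges. We extract
a short sequence from it by binary search, and take shortcuts while executing that
sequence.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Write $W=P_0P_1\cdots P_\ell$, where $P_0$ is the first edge. Once the lengths of
the pieces are known, Fact~\ref{fact:trees} gives the vertex at any position of $W$
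in $O(\log n)$ amortized time.

\emph{Extracting the sequence.}
Suppose that $g$ is a tree edge and that a prefix $P_0\cdots P_j$ ends in $S(g)$.
Initially this holds for $g=z$ and $j=\ell$. The prefix starts at $v\notin S(g)$,
so binary search finds an arc $g'$ on it with its tail outside $S(g)$ and its head
inside. If $g'=P_0$, we stop. Otherwise $g'$ lies on a piece $P_i$ with
$1\le i\le j$. This piece runs toward $v$ in the tree containing $g'$, so its first
vertex belongs to $S(g')$. We repeat with $g'$ and the prefix $P_0\cdots P_{i-1}$.

In $O((\ell+1)\log^2n)$ amortized time this gives distinct edges
$g_0=P_0,g_1,\dots,g_r=z$ with $r\le\ell+1$, such that $g_{i-1}$ has exactly one end
in $S(g_i)$ for each $i\ge1$.

\emph{Executing the sequence.}
We use the following observation. Let $Q$ be the path in a tree between the ends of
an edge $e$, and replace an edge of $Q$ by $e$. The result is a spanning tree. For
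each tree edge $g\notin Q$, the set $S(g)$ is unchanged, because $g$ is still the
only tree edge leaving it.

Starting from $i=0$, we maintain that $g_i$ is in no tree, while
$g_{i+1},\dots,g_r$ are in their original trees and have their original sets
$S(\cdot)$. Let $T_c$ contain $g_{i+1}$, and let $Q$ be the path in $T_c$ between
the ends of $g_i$. Then $g_{i+1}\in Q$.
\begin{itemize}
\item In cautious mode, if $Q$ contains $v\rho$, replace $v\rho$ by $g_i$ and stop.
\item Otherwise take the largest $h$ with $g_h\in Q$ and replace $g_h$ by $g_i$.
Stop if $h=r$, and continue with $i=h$ if not.
\end{itemize}
No edge after $g_h$ in the sequence lies on $Q$, so the observation preserves the
invariant. On termination every displaced real edge is back in a tree, and exactly
one virtual edge is gone. In cautious mode a surviving edge $v\rho$ never lay on
$Q$, so its set $S(v\rho)$, and hence $X_c$, is unchanged.

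To find $h$, label each $g_j$ by $j$ in its original tree and query the largest
label on $Q$. Inserted edges are unlabeled, and all labels are erased at the end.
There are at most $r$ steps, each using $O(1)$ tree operations.
\end{proof}

\section{Sparsifying the Residual Graph}\label{sec:sparse}

\subsection{Searching near the pivots}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $X=X_c$, and let $vx$ be an uncovered edge owned by $v$. If $x\notin X$, this
edge is the trail. Otherwise $x$ is a root of no forest, so its $k$ outgoing arcs
are real. Their heads are distinct because the graph is simple. Inspect them one at
a time, and stop if a head lies outside $X$. This takes at most $|X|$ inspections,
and such a head gives a trail with two edges.

Suppose that all $k$ heads lie in $X$, so that $|X|>k$. Let $Y$ consist of $x$ and
all these heads other than $v$. Then $k\le|Y|\le k+1$. Inspect the covered edges
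$y\mu(y)$ for $y\in Y$. Each $\mu(y)$ is a root of $F_c$ different from $v$, so it
lies outside $X$. In particular, these edges are distinct.

Suppose that $y\mu(y)\in T_d$ is directed from $\mu(y)$ to $y$ in $D_v$. Since
$\mu(y)$ is adjacent to $\rho$ in $T_d$, the path from $\rho$ to $v$ in $T_d$ begins
$\rho,\mu(y),y$. This can hold for at most one of our edges in each tree. It holds
for none in $T_c$, where the path is the single edge $\rho v$. So at most $k-1$ of
the edges point this way, and some $y\in Y$ has the arc $y\to\mu(y)$. The trail is
$v,x,y,\mu(y)$, or $v,x,\mu(x)$ if $y=x$.
\end{proof}

\subsection{A balanced subgraph that survives exchanges}

We turn to Lemma~\ref{lem:star}. Choose the roots afresh so that $v$ is a root of
every forest. Remove the arcs entering $v$ from $D_v$, give the other arcs capacity
one, and compute an integral maximum flow $f$ from $v$ to $\rho$. Let $q\le k$ be
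its value, so that $f$ uses $q$ edges of $A$. We prove the next lemma below.

\begin{lemma}\label{lem:realize}
The $q$ edges of $A$ used by $f$ can all be added to the forests in
$O(kn\log^2n)$ total time.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:star}]
Let $S\subseteq V$ be the source side of a minimum cut. There are $k(|S|-1)$ tree
arcs with tail in $S$, and exactly $e_I(S)$ of them have their head in $S$. Thus
\[
q=k(|S|-1)-e_I(S)+|\{e\in A: e\text{ leaves }S\}|.
\]
An independent extension of $I$ adds at most $k(|S|-1)-e_I(S)$ edges inside $S$, so
it contains at most $q$ edges of $A$. Lemma~\ref{lem:realize} therefore produces a
base. The network has $O(kn)$ arcs, and Fact~\ref{fact:flow} gives the time bound.
\end{proof}

Discard the edges of $A$ not used by $f$. Give every remaining edge of $D_v$,
except the edges $v\rho$, an \emph{anchor}: its head if $f$ uses it, and its tail
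otherwise. Each $x\in V\setminus\{v\}$ has $k$ outgoing arcs and conserves flow, so
\begin{equation}\label{eq:anchor}
\text{each $x\in V\setminus\{v\}$ anchors exactly $k$ edges, and $v$ anchors none.}
\end{equation}
An arc of the current residual graph is \emph{live} if its anchor is its head.
Condition~\eqref{eq:anchor} says that as many live arcs enter each
$x\in V\setminus\{v\}$ as leave it. The condition does not mention directions, so
this balance persists when tree paths are reversed.

We do not store the anchors of tree edges. We store only the numbers $a_c(x)$ of
edges of $T_c$ anchored at $x$, for $x\in V\setminus\{v\}$. Call $(x,c)$ a
\emph{gap} if $a_c(x)=0$. Call $x$ \emph{overfull} if it anchors an uncovered edge
or if $a_c(x)\ge2$ for some $c$. By~\eqref{eq:anchor}, every overfull vertex has a
gap.

\begin{definition}[Leg]
The leg of a gap $(x,c)$ is the directed path in $T_c$ from $x$ to the first later
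vertex $y$ with $y=\rho$ or $a_c(y)\ge2$.
\end{definition}

\begin{lemma}\label{lem:legs}
Under~\eqref{eq:anchor}, every gap has a leg. Legs consist of live arcs and avoid
$v$. Legs with different starting vertices are edge-disjoint.
\end{lemma}
\begin{proof}
The outgoing arc of $x$ in $T_c$ is not anchored at $x$, so it is live. Its head
$y$ anchors it, and hence $y\ne v$. If the leg does not end at $y$, then
$a_c(y)=1$, so the outgoing arc of $y$ is live as well. We continue in this way.
The tree path leads to $v$, so the leg must end before reaching it.

Legs in different trees share no edge. Suppose that two legs in $T_c$ with
different starts meet, and let $w$ be their first common vertex. If $w$ were the
start of one, the other would enter it by a live arc, contradicting $a_c(w)=0$. So
two different live arcs enter $w$, and both legs end there.
\end{proof}

One leg from each overfull vertex gives a compressed subgraph of the residual graph
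with fewer than $n$ arcs. Walking in it either reaches $\rho$ or closes a cycle that
we can cancel.

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
Keep a list of the gaps at each vertex. In $T_c$, mark $\rho$ and all vertices $y$
with $a_c(y)\ge2$. Setting this up takes $O(kn\log n)$ time. The end of a leg is
then found by one query for the nearest marked ancestor.

\emph{Finding a trail.}
Take an uncovered edge $vx_1$. It is anchored at $x_1$, so $x_1$ is overfull. Follow
a leg from $x_1$ to its end $x_2$. Unless $x_2=\rho$, this vertex is overfull, so we
can follow a leg from it, and so on. Keep these legs on a stack.

Suppose that the leg from $x_j$ ends at an earlier vertex $x_i$. By
Lemma~\ref{lem:legs}, the legs from $x_i,\dots,x_j$ form a closed trail of live
arcs. Move the anchor of each of its arcs from the head to the tail. This
preserves~\eqref{eq:anchor}. For a leg from $x$ to $y$ in $T_c$, the only effect on
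the stored numbers is that $a_c(x)$ rises from $0$ to $1$ and $a_c(y)$ drops by one.
The ends of these legs are distinct, so every number that drops stays positive.
Thus each canceled leg removes one gap and takes $O(\log n)$ amortized time.

Pop the canceled legs. If $i>1$, also pop the leg from $x_{i-1}$ and resume at
$x_{i-1}$. Otherwise resume at $x_1$. In both cases the current vertex is still
overfull. The paths left on the stack are still legs: the numbers at their ends did
not change, and no number equal to $1$ changed.

\emph{Augmenting.}
When a leg reaches $\rho$, let $z$ be its last edge. Let $W$ consist of $vx_1$
followed by all the earlier legs on the stack. The last leg starts in $S(z)$, so by
Lemma~\ref{lem:legs} the pair $(W,z)$ is an augmenting trail with fewer than $n$
pieces. Apply Lemma~\ref{lem:exchange} in plain mode, and let every edge keep its
anchor. The deleted edge $z$ was anchored at $\rho$, so~\eqref{eq:anchor} still
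holds. The vertex $v$ remains a root of every forest.

The numbers $a_c(x)$ change only on account of edges that enter a new tree. There
are at most $n$ such edges. Each was a live arc of $W$, so its anchor is its head on
$W$, which we know. We update the numbers, marks and lists accordingly. This creates
at most $n$ gaps.

\emph{Total time.}
There are at most $kn$ gaps initially, and at most $qn\le kn$ are created. Hence at
most $2kn$ legs are canceled, and at most as many other legs are popped with them.
In particular, every search reaches $\rho$. At most $qn$ further legs take part in
augmentations. Following legs thus costs $O(kn\log n)$ in total, and the $q$
exchanges cost $O(kn\log^2n)$.
\end{proof}

\section{Reduction to Oriented Graphs}\label{sec:reduction}

Theorem~\ref{thm:main} follows from two more lemmas. The first is a form of the
known greedy sparsification for matroid packing; see~\cite{Kar98,Qua24}.

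\begin{lemma}\label{lem:ni}
Let $H$ consist of the edges of $G$ with NI index at most
$K=\lfloor k\ln(kn)\rfloor+2$. Every base of $H$ is a base of $G$.
\end{lemma}

\begin{lemma}\label{lem:reduce}
A base of a graph with $M=n^{O(1)}$ edges can be computed in an expected
$2^{O(\sqrt{\log n})}$ rounds. Each round takes $(M+kn)^{1+o(1)}$ time, plus at most
one call to Theorem~\ref{thm:oriented} on a subgraph.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Repeatedly delete a vertex of degree at most $k$. Its edges can be added to any
solution for the remaining graph, one per forest, so an optimal solution there
extends to an optimal solution of the whole graph. This takes $O(m)$ time.

If $n'>0$ vertices remain, then $kn'\le2m$, and $k<n'$ if the graph is simple.
Lemma~\ref{lem:ni} leaves $O(kn'\log n)$ edges. By Lemma~\ref{lem:reduce} and
Theorem~\ref{thm:oriented}, the remaining work takes $k^2n'\cdot n^{o(1)}$ expected
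time in general, and $n'\min\{n',k^2\}\cdot n^{o(1)}$ for simple graphs. Finally,
\[
n'\min\{n',k^2\}\le n'\cdot(n')^{1/3}(k^2)^{2/3}=(kn')^{4/3}\le(2m)^{4/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ni}]
Let $I$ be a base of $H$, and call its maximal tight sets \emph{parts}. Every edge
of $H$ between two parts belongs to $I$. Among any $p$ parts there are at most
$k(p-1)$ such edges, by Fact~\ref{fact:nw} applied to their union.

Suppose that an edge $e\notin H$ joins two parts. For each $i\le K$, its ends lie
in one component $C_i$ of $N_i$, and $C_1\supseteq\dots\supseteq C_K$. Let $p_i\ge2$
be the number of parts meeting $C_i$. For $h\ge i$, the tree $N_h[C_h]$ has at least
$p_h-1$ edges between these parts. Hence
\[
s_i:=\sum_{h=i}^K(p_h-1)\le k(p_i-1).
\]
It follows that $s_{i+1}=s_i-(p_i-1)\le(1-1/k)s_i$. So
$s_K\le e^{-(K-1)/k}\,kn<1$, which contradicts $s_K=p_K-1\ge1$.
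\end{proof}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{Extend}$(I,U)$, for an independent set $I$ disjoint from $U$}
\label{alg:extend}
$u\gets|U|$\;
\While{true}{
  remove from $U$ all edges spanned by $I$\;
  \lIf{$U=\emptyset$}{\Return $I$}
  $J\gets$ a largest subset of $U$ such that $I\cup J$ has a $k$-orientation\;
  \lIf{$|J|<u/\Lambda^2$}{leave the loop}
  $I\gets$ a base of $I\cup J$, computed by Theorem~\ref{thm:oriented}\;
  $U\gets U\setminus J$\;
}
put each edge of $U$ into $U'$ independently with probability $1/\Lambda$\;
$I'\gets\textsc{Extend}(I,U')$\;
$U''\gets$ the edges of $U\setminus U'$ not spanned by $I'$\;
\Return \textsc{Extend}$(I',U'')$\;
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Let $\Lambda=2^{\lceil\sqrt{\log_2n}\rceil+1}\ge4$. Run Algorithm~\ref{alg:extend}
with $I=\emptyset$ and with $U$ the whole edge set. An edge is dropped only when the
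retained edges span it, so every call returns a base of its input $I\cup U$.

\emph{Cost of a round.}
A round is one iteration of the loop. Spanned edges are identified by
Lemma~\ref{lem:tight} in the appendix. To find $J$, form a network with a unit arc
from a source to each edge of $I\cup U$, unit arcs from each edge to its two ends,
and an arc of capacity $k$ from each vertex to a sink. Start with the flow given by
a $k$-orientation of $I$. Augment it to a maximum flow without using residual arcs
into the source, so that the edges of $I$ stay saturated. By Fact~\ref{fact:flow},
this yields $J$ and the orientation within the stated time.

\emph{Number of rounds.}
Each completed iteration removes at least $u/\Lambda^2$ edges from $U$. A call
therefore makes at most $\Lambda^2+1$ rounds of its own.

Suppose that the call leaves the loop, and let $g=\operatorname{rank}(I\cup U)-|I|$
at that time. Some $g$ edges of $U$ extend $I$ to an independent set, and that set
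has a $k$-orientation. Hence $g\le|J|<u/\Lambda^2$.

Clearly $\mathbb E|U'|\le u/\Lambda$. For $U''$ we use the argument
of~\cite{KKT95}. Reveal the sample one edge at a time. Call an edge \emph{new} if it
is not spanned by $I$ together with the previously sampled edges. Each new edge is
sampled with probability $1/\Lambda$. At most $g$ new edges are sampled, since each
raises the rank. So the expected number of new edges is at most $\Lambda g$. Every
edge of $U''$ is new, which gives $\mathbb E|U''|\le u/\Lambda$.

Let $\alpha=2/\log_2\Lambda\le1$, and give a call the weight $u^\alpha$. By
concavity, its two recursive calls have expected total weight at most
$2(u/\Lambda)^\alpha=u^\alpha/2$. Summing over the levels of the recursion, the
expected weight of all calls is at most $2M^\alpha$. A call with $u\ge1$ has weight
at least one, and a call with $u=0$ makes no recursive calls. The expected number of
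calls is thus $O(M^\alpha)$, and the expected number of rounds is
$O(\Lambda^2M^\alpha)=2^{O(\sqrt{\log n})}$.
\end{proof}

\appendix
\section{Computing Tight Sets}

Maximal tight sets are also computed in~\cite{GW92}. We include a short argument
for the bound used above.

\begin{lemma}\label{lem:tight}
Given $F_1,\dots,F_k$, the maximal tight sets of their union $I$ can be computed in
$O(kn\log n)$ time.
\end{lemma}
\begin{proof}
We refine a partition of $V$, starting from $\{V\}$, and delete forest edges as soon
as they join different parts. Root every forest. For each part $P$ and each $c$,
keep a list of the vertices of $P$ that have no remaining parent edge in $F_c$.
These vertices correspond to the components of $F_c[P]$.

While some list has two entries, explore the two components at equal speed until
one is exhausted, and make that one a new part. A tight set is connected in $F_c$,
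so it is never split. When no list has two entries, every part is tight. The parts
are then the maximal tight sets.

Finding a new part $P'$ and updating the lists takes
$O(\sum_{x\in P'}(k+\deg_I x))$ time. The new part has at most half the vertices of
the part it came from, so each vertex moves at most $\log_2n$ times. Since
$|I|\le kn$, the bound follows.
\end{proof}

\end{document}
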